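# Waves on the 120° wedge and Stokes' convexity conjecture at every depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every extreme gravity water wave is strictly convex between its crests. The result covers periodic waves of any depth and extreme solitary waves. Convexity, conjectured by Stokes, was previously known in infinite depth.

The linearized Bernoulli condition is a Steklov problem on a domain with a corner. We compare it with the corresponding problem on the infinite wedge, whose solutions split into two oscillating waves and a family of decaying modes. The solution generated by dilations carries neither wave. This fixes its nodal structure, and with it the sign of the curvature.

## 1. Introduction

Fix $g>0$ and $0<D\le\infty$. Let $\Omega=\{(x,y):-D<y<\eta(x)\}$, where $\eta>-D$ is continuous. A steady irrotational gravity wave is a solution of

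$$
\Delta\psi=0\ \text{ in }\Omega,\qquad \psi=0,\quad |\nabla\psi|^2=-2gy\ \text{ on }y=\eta(x). \tag{1.1}
$$

Heights are measured from the level at which the surface speed vanishes. We are interested in waves whose crests reach this level.

**Definition 1.1** (Extreme waves). Let $(\eta,\psi)$ solve (1.1) with $\psi\in C^1(\overline\Omega)$. Suppose that $\eta$ and $\psi$ are even in $x$, that $\eta(0)=0$, and that one of the following holds.

* *Periodic case.* Both $\eta$ and $\psi$ have period $2\ell$ in $x$. Either $D<\infty$ and $\psi=-Q$ on $y=-D$, or $D=\infty$ and $\nabla\psi\to(0,c)$ uniformly as $y\to-\infty$, with $c>0$.
* *Solitary case.* We have $\ell=\infty$, $D<\infty$, $\psi=-Q$ on $y=-D$, and $\nabla\psi\to(0,c)$ uniformly as $|x|\to\infty$, with $c>0$.

We call $(\eta,\psi)$ an *extreme wave* if, in addition,

1. $\eta$ is decreasing on $[0,\ell)$;
2. away from the crests, $\eta$ and $\psi$ are real-analytic up to the surface and $\psi_y>0$ in $\overline\Omega$;
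3. $\eta'(x)\to-1/\sqrt3$ as $x\to0^+$.

These are the classical waves of greatest height. They were constructed by Toland [To78] in infinite depth, and by Amick and Toland [AT81a, AT81b] in the solitary and finite-depth cases. Analyticity follows from Lewy's theorem [Le52]. Property (3), the 120° corner, was proved by Amick, Fraenkel and Toland [AFT82] and by Plotnikov [Pl82].

Let $\beta_1=1.8027\ldots$ be the least positive root of $\beta\tan(\pi\beta/2)=-1/\sqrt3$.

**Theorem 1.2.** *Let $(\eta,\psi)$ be an extreme wave. Then*

$$
\eta''(x)>0\qquad\text{for all }0<x<2\ell. \tag{1.2}
$$

*Moreover, there are $\kappa,\delta>0$ such that*

$$
\eta''(x)=\kappa\,x^{(3\beta_1-5)/2}\big(1+O(x^\delta)\big),\qquad x\to0^+. \tag{1.3}
$$

In particular, away from its crests an extreme wave is everywhere inclined at less than 30°. The theorem applies to every extreme wave, so it does not depend on any uniqueness statement. It concerns irrotational flow only. With constant vorticity, convexity can fail according to the computations in [DHS23].

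**Previous work on the shape of extreme waves**

Stokes [St80] conjectured that the highest wave has a 120° corner at each crest and is convex between crests. Plotnikov and Toland [PT04] proved that a convex extreme wave exists in infinite depth. Kobayashi [Ko10] then gave a computer-assisted proof that the infinite-depth extreme wave is unique. To our knowledge, convexity was not known for any finite depth, nor in the solitary case. Theorem 1.2 settles these cases. It also gives a short proof, without computation, for every extreme wave in infinite depth.

The exponent $\beta_1$ goes back to Grant [Gr73]. Rigorous expansions at the crest appear in [AF87, Mc87] and, for finite depth with vorticity, in [KL21]. They give no information away from the crest. For the Whitham model equation, a convex highest wave was constructed with computer assistance in [EGV18].

Smooth waves are a poor guide to convexity. Close to the extreme wave their inclination exceeds 30° [Mc97], and numerically it oscillates more and more often [CG93, DHS23]. We therefore work with the extreme wave itself.

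**The Steklov problem at the crest**

Equation (1.1) is invariant under horizontal translations and under dilations centered on the line $y=0$. The generators

$$
v=\psi_x,\qquad b=x\psi_x+y\psi_y-\tfrac32\psi \tag{1.4}
$$

therefore satisfy the linearized Bernoulli condition. This is a weighted Steklov condition, as in Plotnikov's analysis [Pl91]. For an extreme wave it is posed on a domain with a corner, and the weight has a singularity of Hardy type there.

Galkowski, Malagutti and Wang [GMW26] study the Steklov problem on a curvilinear polygon by replacing each corner with an infinite wedge. On the wedge they write a solution as an incoming wave, an outgoing wave, and a remainder whose decay is determined by the opening angle. Our analysis of $b$ at the crest has a similar form. Because our weight is singular, their theorems do not apply directly, and we prove the decomposition we need by separation of variables, in the manner of Kondrat'ev [Kon67]. Its global consequence is the following.

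**Theorem 1.3.** *For every extreme wave, $b(0,y)\ge0$ for $-D<y<0$. Moreover, $|y|^{-3\beta_1/2}\,b(0,y)$ has a positive limit as $y\to0^-$.*

### 1.1. Sketch of the strategy and outline of the paper

On the surface, $b/v$ is the abscissa at which the tangent line meets $y=0$. Convexity says that this abscissa is monotone. It is therefore a statement about the zeros of the functions $b-Xv$, $X\in\mathbb R$.

Section 2 shows that these functions all solve the same Steklov problem, and that each is monotone along the bed and up the vertical line below the trough.

Section 3 treats the corner. The waves on the wedge are $r^{\pm i\tau}$, where $\tau$ is the frequency found by Longuet-Higgins and Fox [LF77]. Neither is present in $b$. Hence $b$ is asymptotic to a decaying mode, and each decaying mode changes sign in the angular variable.

Section 4 follows the resulting nodal domains across the fluid. This gives Theorem 1.3. A second application of the argument, centered at an arbitrary point of the surface, gives Theorem 1.2.

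The nodal argument draws on familiar devices. Nodal sets of symmetry generators are used to locate critical points in [CC98]. Sign changes of solutions of a linearized nonlocal equation are counted in [FL13]. The equation for the quotient of two solutions is used in [BCN97]. Apart from these ideas, the proofs use only the maximum principle, the Hopf lemma and standard local elliptic estimates.

## 2. The dilation fields in the hodograph plane

In this section we flatten the surface and collect the properties of the functions (1.4) away from the crest.

**Outline of the strategy.** We take the complex potential as the independent variable. The Steklov condition then follows from one differentiation. The same formula gives monotonicity on the bed and on the trough line. When the half-period is unbounded, we truncate it at a place where the resulting sign pattern is preserved.

### 2.1. The Steklov condition

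Let $z=x+iy$, and let $\zeta=s+it$ be the complex potential, with $t=\psi$ and $\zeta=0$ at $z=0$. Since $\psi_y>0$, the map $z\mapsto\zeta$ takes $\Omega\cap\{0<x<\ell\}$ conformally onto

$$
S=(0,L)\times(-Q,0).
$$

Here $L=\infty$ in the solitary case, and we put $Q=\infty$ when $D=\infty$. We call $t=0$ the *surface*, $s=0$ the *crest line*, $s=L$ the *trough line* and $t=-Q$ the *bed*. From now on all functions are regarded as functions of $\zeta$, and a prime on a holomorphic function denotes $d/d\zeta$. Write

$$
\frac{d\zeta}{dz}=u+iv=e^{F},\qquad F=\log q+i\theta,\qquad |\theta|<\frac\pi2 .
$$

The angle $\theta$ vanishes on the crest line, the trough line and the bed, so $F$ extends across them by reflection. On the surface,

$$
\frac{d\eta}{dx}=-\tan\theta,\qquad x_s=\frac{\cos\theta}{q},\qquad y_s=-\frac{\sin\theta}{q},\qquad q^2=-2gy .
$$

Differentiating the last identity gives

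$$
\theta_t=(\log q)_s=\frac{g\sin\theta}{q^3},\qquad q^3=3g\int_0^s\sin\theta(\sigma,0)\,d\sigma\qquad\text{on }t=0. \tag{2.1}
$$

The function $\theta$ is bounded and harmonic, with nonnegative boundary values that are not all zero. Hence $\theta>0$ in $S$. By (2.1) and the Hopf lemma, $\theta>0$ also on the surface for $0<s<L$. Thus $v=q\sin\theta$ is positive at all these points. We also have $\theta_t>0$ on the bed for $0<s<L$, and $\theta_s\le0$ on the trough line.

For $X\in\mathbb R$ define

$$
H_X=(z-X)e^F-\tfrac32\zeta,\qquad f_X=\operatorname{Im}H_X=b-Xv .
$$

Since $z'=e^{-F}$,

$$
H_X'=(z-X)e^FF'-\tfrac12,\qquad \partial_tf_X=\operatorname{Re}H_X',\qquad \partial_sf_X=\operatorname{Im}H_X'. \tag{2.2}
$$

On the crest line $H_0$ is purely imaginary and $f_X=b$. In particular, $b$ extends across that line as an even harmonic function.

**Lemma 2.1** (Steklov condition). *Let $w=gq^{-3}\cos\theta-\theta_s$. On the surface, for $0<s<L$,*

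$$
\partial_tf_X=wf_X,\qquad \partial_tv=wv,\qquad \partial_s\Big(\frac bv\Big)=\frac{|y|\,\theta_s}{\sin^2\theta}. \tag{2.3}
$$

*Proof.* On the surface, $f_X=(x-X)v+yu$ and $F'=gq^{-3}\sin\theta+i\theta_s$. Also

$$
\big((x-X)u-yv\big)\sin\theta=f_X\cos\theta-qy.
$$

By (2.2),

$$
\partial_tf_X=\frac g{q^3}\big(f_X\cos\theta-qy\big)-\theta_sf_X-\frac12=wf_X,
$$

because $-gy/q^2=1/2$. The second identity follows from $v=f_0-f_1$. For the third, differentiate $b/v=x+y\cot\theta$ and use $x_s+y_s\cot\theta=0$. ∎

### 2.2. Signs on the bed and the trough line

We work in rectangles $R=[0,L']\times[-Q',0]$. We take $L'=L$ if $L<\infty$ and $Q'=Q$ if $Q<\infty$. An infinite side is replaced by a finite one.

Split $\partial R\setminus\{0\}$ into three arcs:

* the open left side $\Gamma_c$;
* the closed arc $\Gamma_o$ formed by the lower and right sides;
* the open upper side $\Sigma$.

Order the boundary counterclockwise, starting from $0$. Thus $\Gamma_c$ comes first, then $\Gamma_o$, then $\Sigma$.

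**Definition 2.2** (Admissible rectangles). We say that $R$ is *admissible for $X$* if $f_X$ has at most one zero on $\Gamma_o$, and every point of $\Gamma_o$ where $f_X>0$ precedes every point of $\Gamma_o$ where $f_X<0$.

**Lemma 2.3** (Existence of admissible rectangles). *For each $X\in\mathbb R$, every compact subset of $\overline S$ lies in a rectangle admissible for $X$. In particular, $f_X\not\equiv0$.*

*Proof.* 1. On the bed, $e^F=q$ and $F'=\theta_t>0$. Hence $\partial_sf_X=yq\theta_t<0$ by (2.2). On the trough line, $e^F=q$ and $F'=i\theta_s$. Hence

$$
\partial_tf_X=|y|q\theta_s-\tfrac12<0.
$$

If $L$ and $Q$ are finite, $f_X$ is therefore strictly decreasing along $\Gamma_o$.

2. Suppose $Q=\infty$. As $y\to-\infty$ we have $u\to c$, $v\to0$ and $t=cy+o(|y|)$, while $x$ stays bounded. Therefore

$$
f_X=(x-X)v+yu-\tfrac32t=\tfrac c2|y|+o(|y|).
$$

For large $Q'$, the function $f_X$ is positive on the lower side of $R$. Step 1 applies on the right side.

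3. Suppose $L=\infty$. Since $q\to c$, (2.1) shows that $\theta(\cdot,0)$ is integrable on $(0,\infty)$. The odd extension of $\theta$ is the Poisson integral, in a strip, of its boundary values. Hence $\theta\in L^1(S)$.

On the surface, $\theta_t=p\theta$ with $p=gq^{-3}\sin\theta/\theta$, which is bounded for $s\ge1$. Local estimates show that $\theta$, and then $p$, is uniformly Hölder continuous for $s\ge2$. The Schauder estimate now gives, for $\sigma\ge4$,

$$
m(\sigma):=\sup_t|\nabla\theta(\sigma,t)|\le C\int_{\sigma-1}^{\sigma+1}\int_{-Q}^0\theta\,dt\,ds .
$$

Thus $m$ is integrable at infinity, and there are $\sigma_n\to\infty$ with $\sigma_nm(\sigma_n)\to0$. On $s=\sigma_n$ we have $|z|\le C\sigma_n$, $q\le C$ and $|F'|\le m(\sigma_n)$. By (2.2), $\partial_tf_X\to-\frac12$ uniformly there. Take $L'=\sigma_n$ with $n$ large and apply Step 1 on the bed. ∎

## 3. The Steklov problem at the corner

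We now determine the behavior of $b$ at the crest.

**Outline of the strategy.** In logarithmic coordinates the Steklov weight tends to a constant. The limiting problem is the one on the exact 120° wedge. We first show that a decaying solution contains no wave and splits into decaying modes and a controlled error. We then use this decomposition three times: to improve the decay of $b$, to exclude vanishing to infinite order, and to extract the leading mode.

### 3.1. Reduction to the wedge

Put

$$
\zeta=-ie^{\omega},\qquad \omega=\xi+i\alpha,\qquad 0\le\alpha\le\frac\pi2,\qquad r=|\zeta|=e^\xi .
$$

The crest line is $\alpha=0$, the surface is $\alpha=\pi/2$, and the crest is $\xi=-\infty$. For $\xi$ sufficiently negative, $b$ is harmonic in $(\xi,\alpha)$ and, by Lemma 2.1,

$$
b_\alpha=0\ \text{ on }\alpha=0,\qquad b_\alpha=W(\xi)\,b\ \text{ on }\alpha=\frac\pi2. \tag{3.1}
$$

By (2.1), the coefficient is

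$$
W=sw=\big(\cot\theta\,\operatorname{Re}F_\omega-\operatorname{Im}F_\omega\big)\big|_{\alpha=\pi/2}. \tag{3.2}
$$

**Lemma 3.1** (Convergence to the wedge). *As $\xi\to-\infty$, we have $F_\omega\to\frac13$ uniformly in $\alpha$, and $W\to1/\sqrt3$. All derivatives of $F_\omega$ and $W$ are bounded. Moreover,*

$$
q\asymp r^{1/3},\qquad |z|=O(r^{2/3}),\qquad b=O(r).
$$

*Proof.* The bounded harmonic function $\theta$ vanishes on $\alpha=0$. By Definition 1.1(3), it tends to $\pi/6$ along $\alpha=\pi/2$. The Poisson formula gives $\theta-\alpha/3\to0$ uniformly.

Let $J=\int_0^s\sin\theta(\sigma,0)\,d\sigma$, so that $J/s\to1/2$. By (2.1), on $\alpha=\pi/2$,

$$
3\theta_\alpha=(\log J)_\xi=e^{\xi-\log J}\sin\theta .
$$

The right side is bounded, so $\theta$ is uniformly Hölder continuous. Repeated use of the Schauder estimates in this identity bounds every derivative of $\theta$. By interpolation, the derivatives of $\theta-\alpha/3$ tend to zero. This proves the statements about $F_\omega$ and, by (3.2), those about $W$.

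On the surface, $q^3=3gJ\asymp r$. Since $F_\omega$ is bounded, $q\asymp r^{1/3}$ for all $\alpha$. Integrating $z'=e^{-F}$ from $0$ gives the bound on $z$, and then $|H_0|=O(r)$. ∎

### 3.2. Waves and decaying modes

The angular problem on the wedge is

$$
-e''=\lambda e\ \text{ on }\big(0,\tfrac\pi2\big),\qquad e'(0)=0,\qquad e'\big(\tfrac\pi2\big)=\tfrac1{\sqrt3}\,e\big(\tfrac\pi2\big).
$$

It has one negative eigenvalue $\lambda_0=-\tau^2$, where $\tau\tanh(\pi\tau/2)=1/\sqrt3$. The remaining eigenvalues are $\lambda_k=\beta_k^2$, $k\ge1$, where

$$
\beta_k\tan\frac{\pi\beta_k}2=-\frac1{\sqrt3},\qquad 2k-\tfrac12<\beta_k<2k. \tag{3.3}
$$

Indeed, $\beta\tan(\pi\beta/2)$ is nonnegative on $[2k-2,2k-1)$. It increases from $-\infty$ to $0$ on $(2k-1,2k)$, and it equals $-(2k-\frac12)$ at $2k-\frac12$.

The normalized eigenfunctions $e_k$ are multiples of $\cosh\tau\alpha$ and $\cos\beta_k\alpha$, and they are uniformly bounded. The wedge thus carries two waves, $e^{\pm i\tau\xi}\cosh\tau\alpha$. The modes that decay at the crest are $e^{\beta_k\xi}\cos\beta_k\alpha$.

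**Lemma 3.2** (Decomposition on the wedge). *Let $f$ be smooth and harmonic on $\{\xi\le\xi_0,\ 0\le\alpha\le\pi/2\}$, with $f\to0$ uniformly as $\xi\to-\infty$. Suppose that*

$$
f_\alpha=0\ \text{ on }\alpha=0,\qquad f_\alpha-\frac f{\sqrt3}=N(\xi)\ \text{ on }\alpha=\frac\pi2 .
$$

*Let $0<a'\le a$, with no $\beta_k$ in $[a',a]$. Assume $|N|\le M\mu$, where $\mu=e^{a\xi}+\epsilon e^{a'\xi}$ and $\epsilon\ge0$. Then there are constants $c_k$ such that*

$$
\Big|f-\sum_{k\ge1,\ \beta_k<a}c_ke^{\beta_k\xi}\cos\beta_k\alpha\Big|\le KM\mu+C_0e^{a(\xi-\xi_0)}. \tag{3.4}
$$

*The constant $K$ depends only on $a$ and $a'$. It is bounded when $a=a'$ ranges over the positive odd integers. The constant $C_0$ depends only on $f$ and $\xi_0$.*

*Proof.* 1. Let $A_k(\xi)=\int_0^{\pi/2}fe_k\,d\alpha$. Two integrations by parts give

$$
\partial_\xi^2A_k=-\int_0^{\pi/2}f_{\alpha\alpha}e_k\,d\alpha=\lambda_kA_k-e_k(\tfrac\pi2)N. \tag{3.5}
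$$

In particular, $A_k(\xi_0)=O(k^{-2})$ as $k\to\infty$. We estimate the $A_k$ separately.

2a. For $k=0$, the homogeneous solutions of (3.5) are the waves $e^{\pm i\tau\xi}$. Since $A_0\to0$, both are absent, and

$$
A_0=-\frac{e_0(\pi/2)}{\tau}\int_{-\infty}^\xi\sin\big(\tau(\xi-\xi')\big)N(\xi')\,d\xi',\qquad |A_0|\le\frac{CM\mu}{a'} .
$$

2b. If $k\ge1$ and $\beta_k<a'$, then for some constant $\tilde c_k$,

$$
A_k=\tilde c_ke^{\beta_k\xi}-\frac{e_k(\pi/2)}{\beta_k}\int_{-\infty}^\xi\sinh\big(\beta_k(\xi-\xi')\big)N(\xi')\,d\xi' .
$$

The last term is bounded by $CM\mu/(a'^2-\beta_k^2)$.

2c. If $\beta_k>a$, the maximum principle for $\partial_\xi^2-\beta_k^2$ on $(-\infty,\xi_0]$ gives

$$
|A_k|\le|A_k(\xi_0)|e^{\beta_k(\xi-\xi_0)}+\frac{CM\mu}{\beta_k^2-a^2}.
$$

3. These bounds are summable, so $f=\sum A_ke_k$ converges locally uniformly. Summing gives (3.4) with $C_0=C\sum_{k\ge1}|A_k(\xi_0)|$. If $a=a'$ is an odd integer, then $|\beta_k-a|\ge\frac12$ by (3.3). Hence

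$$
\sum_k|\beta_k^2-a^2|^{-1}\le\sum_k|\beta_k-a|^{-2}\le C,
$$

uniformly in $a$. ∎

### 3.3. The leading mode

**Proposition 3.3** (The dilation field at the crest). *There are $k\ge1$, $C_*\ne0$ and $\delta>0$ such that, uniformly in $\alpha$,*

$$
b=C_*e^{\beta_k\xi}\cos\beta_k\alpha+O\big(e^{(\beta_k+\delta)\xi}\big), \tag{3.6}
$$

$$
F_\omega-\tfrac13=-\tfrac23\big(\beta_k-\tfrac13\big)C_*e^{(\beta_k-1)\omega}\big(1+O(e^{\delta\xi})\big). \tag{3.7}
$$

*Proof.* We apply Lemma 3.2 to $b$, with $N=(W-1/\sqrt3)\,b|_{\alpha=\pi/2}$. Put

$$
\varkappa=\sup_{\xi\le\xi_0}|W-1/\sqrt3|.
$$

By Lemma 3.1, $\varkappa\to0$ as $\xi_0\to-\infty$.

1. We show $b=O(e^{3\xi/2})$. Take $a'=1$, $a=\frac32$ and $\epsilon>0$. Since $\beta_1>\frac32$, the sum in (3.4) is empty. Choose $\xi_0$ so that $K\varkappa\le\frac12$.

The number $m_\epsilon=\sup_{\xi\le\xi_0}|b|/\mu$ is finite by Lemma 3.1, and $|N|\le\varkappa m_\epsilon\mu$. Thus (3.4) gives $m_\epsilon\le2C_0e^{-3\xi_0/2}$. Let $\epsilon\to0$.

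2. We show $W-1/\sqrt3=O(e^{\xi/2})$. By (3.1) and the Schauder estimates, the first derivatives of $b$ in $(\xi,\alpha)$ are $O(e^{3\xi/2})$. Since $\operatorname{Re}H_0=0$ on $\alpha=0$, the same bound holds for $H_0$ and $\partial_\omega H_0$. Equation (2.2) can be rewritten as

$$
F_\omega-\frac13=\frac{\partial_\omega H_0-\frac13H_0}{H_0+\frac32\zeta}. \tag{3.8}
$$

Therefore $F_\omega-\frac13=O(e^{\xi/2})$. Integrating $\theta_\alpha=\operatorname{Re}F_\omega$ in $\alpha$ gives $\theta=\pi/6+O(e^{\xi/2})$ on the surface. The claim follows from (3.2).

3. Let $a_*=\sup\{a:b=O(e^{a\xi})\}$. We show $a_*<\infty$. Suppose otherwise, and apply (3.4) with $\epsilon=0$ and $a=a'$ an odd integer. All the $c_k$ vanish, because $b=O(e^{a\xi})$.

Since $K$ is bounded, we can fix $\xi_0$, independently of $a$, so that $K\varkappa\le\frac12$. Absorbing as in Step 1 gives

$$
|b|\le2C_0e^{a(\xi-\xi_0)},\qquad \xi\le\xi_0.
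$$

Letting $a\to\infty$ shows that $b=0$ for $\xi<\xi_0$. Then $b\equiv0$, contrary to Lemma 2.3.

4. By Step 2, $N=O(e^{a\xi})$ for some $a>a_*$, which we may take different from all $\beta_k$. Apply (3.4) with this $a=a'$ and $\epsilon=0$. The $c_k$ cannot all vanish, since $a>a_*$. The first nonzero one gives (3.6).

5. It remains to prove (3.7). By Step 2 and interpolation, the $C^{1/2}$ norm of $W-1/\sqrt3$ on a unit interval at $\xi$ is $O(e^{\xi/4})$. The corresponding norm of $N$ is then $O(e^{(\beta_k+1/4)\xi})$. After decreasing $\delta$, the Schauder estimates show that the error in (3.6) may be differentiated once. Hence

$$
H_0=iC_*e^{\beta_k\omega}+O\big(e^{(\beta_k+\delta)\xi}\big),
$$

and this expansion may also be differentiated once. Substitute it and $\zeta=-ie^\omega$ into (3.8). ∎

## 4. Nodal domains and convexity

This section turns the local information of Proposition 3.3 into the two theorems.

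**Outline of the strategy.** We first show that a nodal domain of $f_X$ must reach certain parts of $\partial R$. Two neighboring sectors at a zero on the boundary can then be extended to disjoint arcs across $R$. The order of their endpoints, combined with admissibility, determines their signs. We use this first at the crest and then at an arbitrary point of the surface.

### 4.1. Where nodal domains end

A *nodal domain* of $f_X$ is a connected component of $\{f_X\ne0\}$ in $R\setminus\{0\}$. It is relatively open in $R$ and may contain boundary points.

**Lemma 4.1** (Nodal domains reach the boundary). *Let $R$ be admissible for $X$.*

*(a) Every nodal domain of $f_X$ meets $\Gamma_c\cup\Gamma_o$.*

*(b) If $X=0$, every nodal domain of $f_0=b$ also meets $\Gamma_o\cup\Sigma$.*

*Proof.* 1. We prove (a). Let $Z$ consist of $0$ and the zeros of $f_X$ on $\Gamma_c\cup\Gamma_o$. This set is finite. Indeed, there is at most one zero on $\Gamma_o$. On the crest line, $f_X=b$ is analytic away from $0$ and is nonzero near $0$ by (3.6).

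On $\operatorname{int}R\cup\Sigma$, where $v>0$, define

$$
\Phi=\frac{f_X}{v},\qquad \mathbf J=v^2\nabla\Phi=v\nabla f_X-f_X\nabla v .
$$

The field $\mathbf J$ is divergence free, and its normal component vanishes on $\Sigma$ by Lemma 2.1. It is smooth on $R\setminus\{0\}$. Near $0$, Lemma 3.1 and (2.2) give

$$
|v|+|f_X|=O(r^{1/3}),\qquad |\nabla v|+|\nabla f_X|=O(r^{-2/3}),
$$

so $|\mathbf J|=O(r^{-1/3})$.

2. Suppose that a nodal domain $U$ misses $\Gamma_c\cup\Gamma_o$. Choose $0<\epsilon<\sup_U|\Phi|$. Let $\chi$ be smooth and bounded, with $\chi=0$ on $(-\infty,\epsilon]$ and $\chi'>0$ on $(\epsilon,\infty)$. Set

$$
T=\chi(|\Phi|)\,\mathbf 1_U .
$$

The function $T$ is bounded, and it is smooth on $\operatorname{int}R\cup\Sigma$. It vanishes near each point of $(\Gamma_c\cup\Gamma_o)\setminus Z$, because such a point lies in a different nodal domain.

Remove discs of radius $\rho$ centered at the points of $Z$, and apply the divergence theorem to $T\mathbf J$ on the rest of $R$. Only the circular arcs contribute, and their contribution is $O(\rho^{2/3})$. Since $\Phi$ has one sign on $U$, letting $\rho\to0$ gives

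$$
\int_U\chi'(|\Phi|)\,v^2|\nabla\Phi|^2\,ds\,dt=0 .
$$

Thus $\Phi$ equals a constant $\lambda$ on a nonempty open set. It follows that $f_{X+\lambda}\equiv0$, contrary to Lemma 2.3.

3. We prove (b). Suppose that a nodal domain $U$ of $b$ misses $\Gamma_o\cup\Sigma$. The union of $U$ and its reflection in the crest line is a bounded open set on which $b$ is harmonic. Also $b$ vanishes continuously on its boundary, including at $0$. The maximum principle gives $b=0$ on $U$, a contradiction. ∎

We will use the following standard consequence of the Jordan curve theorem. Suppose two simple arcs start at the same point of $\partial R$, cross the interior of $R$, end on $\partial R$, and are otherwise disjoint. Then they reach the boundary in the same order as they leave their common starting point.

### 4.2. The sign below the crest

**Proposition 4.2** (The first mode is present). *In Proposition 3.3 we have $k=1$ and $C_*>0$. Moreover, $b\ge0$ on the crest line.*

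*Proof.* Let $R$ be admissible for $X=0$.

1. By (3.3), $\cos\beta_k\alpha$ has $k$ simple zeros in $(0,\pi/2)$. Hence (3.6) provides short segments $I_0,\dots,I_k$ issuing from $0$ into the interior of $R$, in order of increasing $\alpha$, such that $b$ has the sign of $(-1)^jC_*$ on $I_j\setminus\{0\}$.

Fix $0\le j<k$. By Lemma 4.1(b), an initial piece of $I_j$ extends within its nodal domain to a simple arc $\gamma_j$ ending at a point $p\in\Gamma_o\cup\Sigma$. By Lemma 4.1(a), an initial piece of $I_{j+1}$ extends in the same way to an arc ending at a point $p'\in\Gamma_c\cup\Gamma_o$.

The two arcs meet only at $0$, because $b$ has opposite signs on them. The first leaves $0$ on the side of the crest line, so $p$ precedes $p'$. Consequently both points lie on $\Gamma_o$. Admissibility now gives $b(p)>0>b(p')$.

We have shown that $(-1)^jC_*>0$ for every $0\le j<k$. Therefore $k=1$ and $C_*>0$.

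2. Step 1 gives an arc $\gamma_0$ from $0$ to a point $p\in\Gamma_o$, with $b>0$ on $\gamma_0\setminus\{0\}$. Suppose that $b<0$ at a point of $\Gamma_c$, and let $U$ be the nodal domain containing that point.

The set $U$ cannot cross $\gamma_0$. It can therefore meet $\partial R$ only in $\Gamma_c$ and in the part of $\Gamma_o$ preceding $p$. On the latter, $b\ge0$ by admissibility. Thus $U$ misses $\Gamma_o\cup\Sigma$, contrary to Lemma 4.1(b).

By Lemma 2.3, $R$ can be taken to contain any given point of the crest line. This completes the proof. ∎

*Proof of Theorem 1.3.* The inequality is part of Proposition 4.2. By (3.7), $F_\omega-\frac13$ is integrable at $\xi=-\infty$, so $qr^{-1/3}$ has a positive limit. On the crest line $|y|=\int_0^r q^{-1}\,dr$, so $|y|r^{-2/3}$ also has a positive limit. The remaining assertion follows from (3.6) with $k=1$ and $C_*>0$. ∎

### 4.3. Proof of Theorem 1.2

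*Proof.* 1. Fix $s_0\in(0,L)$ and put $X=(b/v)(s_0,0)$. Then $f_X(s_0,0)=0$. Choose $R$ admissible for $X$ with $L'>s_0$.

By Proposition 4.2, $f_X=b\ge0$ on $\Gamma_c$. Together with admissibility, this gives the following property:

$$
\text{on }\Gamma_c\cup\Gamma_o,\text{ every point where }f_X>0\text{ precedes every point where }f_X<0. \tag{4.1}
$$

2. The function $H_X$ is holomorphic and nonconstant near $s_0$, and $H_X(s_0)$ is real. Write

$$
H_X=H_X(s_0)+\gamma(\zeta-s_0)^n+O(|\zeta-s_0|^{n+1}),\qquad \gamma\ne0,\quad n\ge1 .
$$

On the surface, $\partial_s\operatorname{Re}H_X=wf_X=O(|s-s_0|^n)$. Hence $\operatorname{Re}\gamma=0$, and

$$
f_X=(\operatorname{Im}\gamma)\operatorname{Re}(\zeta-s_0)^n+O(|\zeta-s_0|^{n+1}).
$$

It follows that there are $n+1$ short segments issuing from $s_0$ into the interior of $R$, on which $f_X$ has alternating signs. Order them from left to right.

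3. Take two consecutive segments. By Lemma 4.1(a), they extend within their nodal domains to arcs ending on $\Gamma_c\cup\Gamma_o$, and these arcs meet only at $s_0$. The endpoint of the left arc precedes the endpoint of the right arc. By (4.1), $f_X$ is positive on the left segment and negative on the right one.

This holds for every consecutive pair. Hence $n=1$ and $\operatorname{Im}\gamma<0$. At $s_0$ we obtain

$$
0>\partial_sf_X=v\,\partial_s\Big(\frac bv\Big)=\frac{v\,|y|\,\theta_s}{\sin^2\theta},
$$

by (2.3). We conclude that $\theta_s<0$ on the surface for $0<s<L$.

4. Suppose $L<\infty$, and consider the trough $\zeta=L$. There $\theta$ is harmonic, is odd in $s-L$, and satisfies (2.1). Its lowest-order homogeneous Taylor term therefore has zero normal derivative on $t=0$. Hence that term is a nonzero multiple of $\operatorname{Re}(\zeta-L)^n$ with $n$ odd.

If $n\ge3$, this polynomial changes sign in $\{s<L,\ t<0\}$, which is impossible because $\theta>0$ in $S$. So $n=1$ and $\theta_s(L,0)<0$.

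5. On the surface,

$$
\frac{d^2\eta}{dx^2}=-\frac{q\,\theta_s}{\cos^3\theta}. \tag{4.2}
$$

Steps 3 and 4, together with symmetry about the trough, give (1.2).

Finally, take the imaginary part of (3.7) on $\alpha=\pi/2$. By Proposition 4.2,

$$
\theta_s=-\tfrac23\big(\beta_1-\tfrac13\big)C_*\sin\frac{\pi(\beta_1-1)}2\;s^{\beta_1-2}\big(1+O(s^\delta)\big),\qquad C_*>0 .
$$

After decreasing $\delta$, each of $\cos\theta$, $qs^{-1/3}$ and $xs^{-2/3}$ equals a positive constant plus $O(s^\delta)$. Substituting in (4.2) gives (1.3). ∎

**Remark 4.3.** For a smooth wave, $b=yu<0$ at the crest, and Proposition 4.2 has no analogue. This is consistent with the fact that every nontrivial smooth periodic wave has inflection points. At an extreme wave $b$ vanishes at the crest, and the wedge has no decaying mode of one sign. That is what forces a nodal line to leave the corner.

## References

[AF87] C. J. Amick and L. E. Fraenkel. On the behavior near the crest of waves of extreme form. *Trans. Amer. Math. Soc.* 299 (1987), 273–298.

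[AFT82] C. J. Amick, L. E. Fraenkel and J. F. Toland. On the Stokes conjecture for the wave of extreme form. *Acta Math.* 148 (1982), 193–214.

[AT81a] C. J. Amick and J. F. Toland. On solitary water-waves of finite amplitude. *Arch. Ration. Mech. Anal.* 76 (1981), 9–95.

[AT81b] C. J. Amick and J. F. Toland. On periodic water-waves and their convergence to solitary waves in the long-wave limit. *Philos. Trans. Roy. Soc. London A* 303 (1981), 633–669.

[BCN97] H. Berestycki, L. Caffarelli and L. Nirenberg. Further qualitative properties for elliptic equations in unbounded domains. *Ann. Scuola Norm. Sup. Pisa* 25 (1997), 69–94.

[CC98] X. Cabré and S. Chanillo. Stable solutions of semilinear elliptic problems in convex domains. *Selecta Math.* 4 (1998), 1–10.

[CG93] G. A. Chandler and I. G. Graham. The computation of water waves modelled by Nekrasov's equation. *SIAM J. Numer. Anal.* 30 (1993), 1041–1065.

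[DHS23] S. A. Dyachenko, V. M. Hur and D. A. Silantyev. Almost extreme waves. *J. Fluid Mech.* 955 (2023), A17.

[EGV18] A. Enciso, J. Gómez-Serrano and B. Vergara. Convexity of Whitham's highest cusped wave. arXiv:1810.10935.

[FL13] R. L. Frank and E. Lenzmann. Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$. *Acta Math.* 210 (2013), 261–318.

[GMW26] J. Galkowski, M. Malagutti and R. P. T. Wang. Scattering for the Dirichlet-to-Neumann map and the Steklov spectrum. arXiv:2610.34588.

[Gr73] M. A. Grant. The singularity at the crest of a finite amplitude progressive Stokes wave. *J. Fluid Mech.* 59 (1973), 257–262.

[KL21] V. Kozlov and E. Lokharu. An asymptotic behaviour near the crest of waves of extreme form on water of finite depth. Preprint, 2021.

[Ko10] K. Kobayashi. On the global uniqueness of Stokes' wave of extreme form. *IMA J. Appl. Math.* 75 (2010), 647–675.

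[Kon67] V. A. Kondrat'ev. Boundary value problems for elliptic equations in domains with conical or angular points. *Trudy Moskov. Mat. Obshch.* 16 (1967), 209–292.

[Le52] H. Lewy. A note on harmonic functions and a hydrodynamical application. *Proc. Amer. Math. Soc.* 3 (1952), 111–113.

[LF77] M. S. Longuet-Higgins and M. J. H. Fox. Theory of the almost-highest wave: the inner solution. *J. Fluid Mech.* 80 (1977), 721–741.

[Mc87] J. B. McLeod. The asymptotic behavior near the crest of waves of extreme form. *Trans. Amer. Math. Soc.* 299 (1987), 299–302.

[Mc97] J. B. McLeod. The Stokes and Krasovskii conjectures for the wave of greatest height. *Stud. Appl. Math.* 98 (1997), 311–333.

[Pl82] P. I. Plotnikov. A proof of the Stokes conjecture in the theory of surface waves. *Dinamika Sploshn. Sredy* 57 (1982), 41–76. English translation: *Stud. Appl. Math.* 108 (2002), 217–244.

[Pl91] P. I. Plotnikov. Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals. *Izv. Akad. Nauk SSSR Ser. Mat.* 55 (1991), 339–366.

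[PT04] P. I. Plotnikov and J. F. Toland. Convexity of Stokes waves of extreme form. *Arch. Ration. Mech. Anal.* 171 (2004), 349–416.

[St80] G. G. Stokes. Considerations relative to the greatest height of oscillatory irrotational waves which can be propagated without change of form. In *Mathematical and Physical Papers*, vol. I, Cambridge, 1880, 225–228.

[To78] J. F. Toland. On the existence of a wave of greatest height and Stokes's conjecture. *Proc. Roy. Soc. London A* 363 (1978), 469–485.
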